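\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Rational Points of Bounded Height on Affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of rational points of height at most $X$ on the affine Grassmannian of a split simple group over a number field. This number is asymptotic to a constant times $X^{h^\vee}(\log X)^{-3/4}\exp(2\sqrt{A\log X})$, where $h^\vee$ is the dual Coxeter number and $A$ is given by an explicit variational problem involving the Dedekind zeta function. As a function of the height, the constant is a positive automorphic function of critical level on the loop group, and we compute its constant term. The proof refines the comparison, due to Garland and Liu, between a loop Eisenstein series and its constant term.
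\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic problem of Diophantine geometry is to count the rational points of bounded height on a projective variety. S. Schanuel \cite{Scha} solved it for projective spaces, and W. Schmidt \cite{Schm} for Grassmannians over $\mathbb{Q}$. J. Franke, Yu. Manin and Yu. Tschinkel \cite{FMT} identified the height zeta function of a flag variety with an Eisenstein series, and deduced asymptotic formulas of the shape $CX^a(\log X)^{b-1}$. This is the origin of the conjectures of Batyrev, Manin and Peyre \cite{BM, Pey}, which have since been proved for other varieties with a large group of symmetries, see for example \cite{ST, Wang}.

In infinite dimensions, H. Garland \cite{Gar2, Gar3} constructed Eisenstein series on loop groups over $\mathbb{Q}$ and proved their convergence, and D. Liu \cite{Liu} extended the theory to number fields. One of these series is the height zeta function of the affine Grassmannian. Hence this ind-variety has only finitely many points of bounded height, and the counting problem of \cite{FMT} makes sense for it. To our knowledge the only published information is the upper bound that follows from convergence. Over $\mathbb{Q}$ it reads $O(X^{h+h^\vee+\e})$, with $h$ and $h^\vee$ the Coxeter and dual Coxeter numbers. We have not seen a conjectural answer in print. Later work treats cuspidal series \cite{GMP} and convergence on other Kac-Moody groups \cite{CLL, CGLLM}; over function fields related series were studied by M. Kapranov \cite{Kap}.

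In this paper we solve the counting problem for all untwisted affine Grassmannians over all number fields. Let $G$ be a split, simple and simply connected group over a number field $F$ with adele ring $\A$, and let
\[
\Gr(F)=G(F((t)))/G(F[[t]]).
\]
For $G=SL_{n+1}$ this is the set of $F[[t]]$-lattices in $F((t))^{n+1}$ of the same volume as the standard one. The basic representation $V_0$ of the centrally extended loop group $\wh G$ embeds $\Gr(F)$ in $\mathbb{P}(V_{0,F})$, and $V_{0,\A}$ carries a natural adelic norm $|\cdot|$. Let $\q$ be an idele with $|\q|>1$, and let $\sigma(\q)$ be the loop rotation $t\mapsto\q t$. Every $g\in\wh G(\A\la t\ra)\sigma(\q)$ defines a height $H_g(x)=|g^{-1}x|$ on $\Gr(F)$; the notation is recalled in Section 2. We put
\[
N(X,g)=\#\{x\in\Gr(F)\mid H_g(x)\le X\},\qquad E(s,g)=\sum_{x\in\Gr(F)}H_g(x)^{-s}.
\]
The second function is the series $E(s,h,g)$ of \cite{Liu}.

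Let $\Lambda_F$ be the completed Dedekind zeta function and set
\[
\omega(z)=\Lambda_F(z)/\Lambda_F(z+1),\qquad Q=\log|\q|.
\]
Let $\Phi_+\supset\Delta$ be the positive and the simple roots of $G$, $\rho$ the half sum of $\Phi_+$, and $(\,,)$ the invariant form for which long roots have square length $2$. Write $k_\alpha=2/(\alpha,\alpha)$ and $\rho_\alpha=\la\rho,\alpha^\vee\ra$. On the closed dominant chamber consider
\begin{equation}\label{f}
f(x)=\sum_{\alpha\in\Phi_+}\int_0^{(\alpha,x)}\log\omega(\rho_\alpha+k_\alpha z)\,dz-Q\Big((\rho,x)+\frac{(x,x)}{2}\Big).
\end{equation}
We shall see that $f$ attains its maximum at a single point $x_0$, which is interior. We define
\[
A=f(x_0)>0,\qquad \zeta=\rho+x_0 .
\]
Equivalently, $\zeta$ is the unique real solution of
\begin{equation}\label{bethe}
\sum_{\alpha\in\Phi_+}\log\omega(\la\zeta,\alpha^\vee\ra)\,\alpha=Q\,\zeta,\qquad \la\zeta,\alpha^\vee\ra>1\ \text{ for all }\alpha\in\Phi_+ .
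\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
For every $g\in\wh G(\A\la t\ra)\sigma(\q)$ with $|\q|>1$ there is a number $\cC(g)>0$ such that, as $X\to\infty$,
\[
N(X,g)\sim\frac{A^{1/4}\,\cC(g)}{2\sqrt{\pi}\,h^\vee}\;\frac{X^{h^\vee}\exp\big(2\sqrt{A\log X}\big)}{(\log X)^{3/4}} .
\]
\end{theorem}

For example, if $G=SL_2$ then $h^\vee=2$ and $A=\int_1^{z_0}(\log\omega(z)-Qz/2)\,dz$, where $z_0>1$ solves $\omega(z_0)=|\q|^{z_0/2}$. The formula does not have the shape familiar from finite dimensions. It has instead the shape of Oppenheim's formula \cite{Opp} for the average number of unordered factorizations of an integer.

The constant $\cC(g)$, which plays the role of Peyre's constant, is described by the next theorem. Let $W$ be the Weyl group of $G$, let $\wt\rho$ be the sum of the affine fundamental weights, and put $\omega^*=\operatorname{Res}_{z=1}\omega(z)$. Let $D$ be the determinant of the Hessian of $-f$ at $x_0$ in the basis of simple coroots.

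\begin{theorem}\label{eis}
$(i)$ The series $E(s,g)$ converges absolutely if and only if $\operatorname{Re}s>h^\vee$, and
\[
E(h^\vee+\e,g)\sim\cC(g)\,e^{A/\e}\qquad(\e\to0^+).
\]
In particular it has no meromorphic continuation to a neighborhood of $s=h^\vee$.
\\
$(ii)$ The function $\cC$ is left $\wh G(F\la t\ra)$-invariant and right $\wh K$-invariant, and $\cC(zg)=|z|^{h^\vee}\cC(g)$ for central ideles $z$.
\\
$(iii)$ For $a\in\wh T(\A)$,
\[
\int_{\wh U(F)\backslash\wh U(\A)}\cC(ua\sigma(\q))\,du=C_0\sum_{y\in W}a^{\wt\rho-y\zeta}\prod_{\alpha\in\Phi_+}\omega(\la\zeta,\alpha^\vee\ra)^{\frac12\operatorname{sgn}(y\alpha)},
\]
where
\[
C_0=D^{-1/2}\prod_{\alpha\in\Delta}(k_\alpha/\omega^*)^{1/2}\prod_{\alpha\in\Phi_+\setminus\Delta}\omega(\rho_\alpha)^{-1/2}.
\]
\end{theorem}

The Schubert cells of $\Gr$ are indexed by the coroot lattice, and the proof also tells us where the points lie.

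\begin{cor}\label{typical}
All but $o(N(X,g))$ of the points of height at most $X$ lie in cells whose index is $W$-conjugate to $(x_0+o(1))\sqrt{A^{-1}\log X}$. In particular no Schubert variety contains a positive proportion of them.
\end{cor}

The idea on which the paper rests is that of \cite{Gar3} and \cite[Section 5]{Liu}. The sum over the cell of a Weyl group element $w$ is compared with its average over the compact quotient of the unipotent group $\wh U$. The average is a Gindikin-Karpelevich product. The comparison is made by bounding operator norms on a finite dimensional piece of a highest weight module, and it costs a factor $\exp(O(l(w)))$. This is harmless for convergence. For counting it is too much, because the relevant cells have length $l(w)\asymp\sqrt{\log X}$, so the loss is as large as the factor $\exp(2\sqrt{A\log X})$.

We therefore average only over a congruence subgroup of $\wh U$ of depth about $\log\log X$. The same norm estimates then give a factor tending to $1$. These partial constant terms are not explicit, but after normalization they do not change when $w$ is lengthened, and so they have a limit. This produces $\cC(g)$. Finally we pass from $E(s,g)$ to $N(X,g)$ by a local limit theorem, as in the probabilistic proof of the Hardy-Ramanujan formula \cite{BD}.

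Our results leave several questions open.

({\bf A}) Theorem \ref{main} comes without an error term, and $\cC(g)$ is obtained as a limit. Only its constant term is given in closed form.

({\bf B}) We do not treat twisted loop groups, other affine flag varieties, or groups of indefinite type.

({\bf C}) The function $\cC$ corresponds to the real solution of (\ref{bethe}). It would be interesting to know whether complex solutions also give automorphic functions of critical level.

\section{Loop Groups and Affine Grassmannians}

This section fixes notation. Proofs of the facts recalled here can be found in \cite{Gar1, Kac} and \cite[Sections 2 and 3]{Liu}.

\subsection{The affine root system}

Let $n$ be the rank of $G$, $\Phi$ its root system and $Q^\vee$ its coroot lattice. We identify the real Cartan subalgebra with its dual by $(\,,)$, so that $\alpha^\vee=k_\alpha\alpha$. The positive integer $\rho_\alpha$, $\alpha\in\Phi_+$, equals $1$ exactly when $\alpha$ is simple. We write $\rho^\vee$ for the half sum of the positive coroots.

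The affine algebra has central element $c$ and derivation $d$, with dual weights $L$ and $\delta$. Its real roots are the $\alpha+j\delta$ with $\alpha\in\Phi$, $j\in\mathbb{Z}$, and
\[
(\alpha+j\delta)^\vee=\alpha^\vee+k_\alpha jc,\qquad \hgt(\alpha+j\delta)=\hgt(\alpha)+jh .
\]
The imaginary roots $j\delta$ have multiplicity $n$ and height $jh$. Let $\alpha_0,\ldots,\alpha_n$ be the simple roots and $\Lambda_0=L,\Lambda_1,\ldots,\Lambda_n$ the fundamental weights, normalized by $\la\Lambda_i,d\ra=0$. Then $\wt\rho=\rho+h^\vee L$. The affine Weyl group $\wt W=W\ltimes Q^\vee$ fixes $\delta$, and the translation by $\nu\in Q^\vee$ acts by
\begin{equation}\label{transl}
T_\nu(\mu+\kappa L)=\mu+\kappa L+\kappa\nu-\Big((\mu,\nu)+\frac{\kappa}{2}(\nu,\nu)\Big)\delta
\end{equation}
for a weight $\mu$ of $G$ and a scalar $\kappa$.

\subsection{Highest weight modules and heights}

Let $r=[F:\mathbb{Q}]$. We write $\A\la t\ra$ for the restricted product of the fields $F_v((t))$ with respect to the rings $\mathcal{O}_v((t))$, and $F\la t\ra=F((t))\cap\A\la t\ra$. The adelic loop group $\wh G(\A\la t\ra)$ has a maximal torus $\wh T(\A)$, a maximal pro-unipotent subgroup $\wh U(\A)$ and a subgroup $\wh K$, for which the Iwasawa decomposition holds. We adjoin the loop rotations $\sigma(\q)$. For $a$ in the extended torus and an integral weight $\mu$ we let $a^\mu$ be the norm of the idele $\mu(a)$, and we extend this notation linearly in $\mu$. Thus $\sigma(\q)^\mu=|\q|^{\la\mu,d\ra}$.

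Let $V_i$ be the irreducible module of highest weight $\Lambda_i$, with its Chevalley lattice and a primitive highest weight vector $v_i$. The \emph{depth} of a weight $\mu$ is $-\la\mu,d\ra$. At a finite place $v$ the lattice defines a norm on $V_{i,F_v}$, which is preserved by $G(\mathcal{O}_v[[t]])$. At an infinite place there is a positive definite hermitian form. For this form the weight spaces are orthogonal, $X_\alpha\otimes t^j$ is adjoint to $X_{-\alpha}\otimes t^{-j}$ (the $X_\alpha$ being Chevalley root vectors), and $\alpha^\vee\otimes t^j$ is adjoint to $\alpha^\vee\otimes t^{-j}$. The adelic norm $|\cdot|$ is the product of the local norms, those at complex places being squared. It is invariant under $\wh K$ and under multiplication by $F^\times$.

For a complex weight $\lambda$ define
\[
\phi_\lambda(kau)=a^{-\lambda-\wt\rho}\qquad(k\in\wh K,\ u\in\wh U(\A),\ a\text{ in the extended torus}).
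\]
If $p\in\wh G(\A\la t\ra)\sigma(\q')$ then
\begin{equation}\label{phi}
\phi_\lambda(p)=|\q'|^{-\la\lambda,d\ra}\prod_{i=0}^n|pv_i|^{-\la\lambda+\wt\rho,\alpha_i^\vee\ra}.
\end{equation}
In particular $\phi_{sL-\wt\rho}(p)=|pv_0|^{-s}$. We put $\|\lambda\|=1+\max_i|\la\lambda,\alpha_i^\vee\ra|$.

From now on we fix
\[
g=u_0a\sigma(\q)k,\qquad b=(u_0a\sigma(\q))^{-1},
\]
with $u_0\in\wh U(\A)$, $a\in\wh T(\A)$, $k\in\wh K$ and $|\q|>1$. Then $H_g(x)=|bx|$. The letter $C$ denotes positive constants which may depend on $F$, $G$, $a$ and $\q$, but not on $u_0$. The same applies to implied constants in Sections 4.1--4.3.

\subsection{Schubert cells}

For $w\in\wt W$ let $\Phi(w)$ be the set of positive roots $\gamma$ with $w^{-1}\gamma<0$. The corresponding root subgroups form a unipotent algebraic group $U^w$ of dimension $l(w)$. With $S_w=\wh U\cap w\wh Uw^{-1}$ we have a unique factorization $\wh U=U^wS_w$. We represent elements of $\wt W$ by rational elements of $\wh K$.

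Let $\cW$ be the set of shortest representatives of $\wt W/W$. The Bruhat decomposition states that every point of $\Gr(F)$ is the line through $\xi wv_0$ for a unique $w\in\cW$ and a unique $\xi\in U^w(F)$. Put $\chi(\beta)=0$ for $\beta\in\Phi_+$ and $\chi(\beta)=1$ for $\beta\in-\Phi_+$.

\begin{lemma}\label{cells}
The set $\cW$ consists of the elements $w=yT_{-\nu}$, where $\nu\in Q^\vee$ is dominant and $y\in W$ satisfies $y\alpha>0$ for all $\alpha\in\Phi_+$ orthogonal to $\nu$. For such $w$,
\begin{equation}\label{inv}
\Phi(w)=\{y\alpha+j\delta\mid\alpha\in\Phi_+,\ \chi(y\alpha)\le j<(\alpha,\nu)\}.
\end{equation}
If $s=h^\vee+\e$ and $\lambda=sL-\wt\rho=\e L-\rho$, then
\begin{equation}\label{wl}
w\lambda=\e L-y(\rho+\e\nu)-\Big((\rho,\nu)+\frac\e2(\nu,\nu)\Big)\delta .
\end{equation}
\end{lemma}
\textit{Proof.} Every element of $\wt W$ is uniquely of the form $yT_{-\nu}$. It lies in $\cW$ exactly when $w\alpha=y\alpha+(\alpha,\nu)\delta$ is positive for all $\alpha\in\Phi_+$, which is the stated condition. Since $w^{-1}(y\alpha+j\delta)=\alpha+(j-(\alpha,\nu))\delta$ for all $\alpha\in\Phi$, we get (\ref{inv}). Formula (\ref{wl}) is a case of (\ref{transl}). \hfill$\Box$

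\medskip

Whenever $w\in\cW$ we use $y$ and $\nu$ in this sense, and we put $\ell=2+|\nu|$. The contribution of a cell is
\[
E_w(\lambda,b)=\sum_{\xi\in U^w(F)}\phi_\lambda(b\xi w).
\]
This is a sum over $\wh U(F)/S_w(F)$, so it is right $\wh U(F)$-invariant in $b$. We have
\[
E(s,g)=\sum_{w\in\cW}E_w(sL-\wt\rho,b).
\]

\section{Partial Constant Terms}

In this section we average $E_w$ over congruence subgroups of $\wh U$. Haar measures on adelic unipotent groups are normalized so that the rational points have covolume $1$.

\subsection{The Gindikin-Karpelevich formula}

The completed zeta function is $\Lambda_F(z)=|\Delta_F|^{z/2}\Gamma_\R(z)^{r_1}\Gamma_{\mathbb{C}}(z)^{r_2}\zeta_F(z)$, with the usual notation. For $\operatorname{Re}z>1$ one has the classical formula
\begin{equation}\label{rk1}
\omega(z)=\int_\A|(x,1)|^{-z-1}\,dx,
\end{equation}
where $|(x,1)|\ge1$ is the standard adelic norm on $\A^2$.

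\begin{lemma}\label{omega}
For real $z>1$ we have $\omega(z)>0$, $\omega'(z)<0$ and $\omega(z)\gg z^{-r/2}$. The function $(z-1)\omega(z)$ is analytic and positive at $z=1$. For real $z>1$ and real $t$,
\begin{equation}\label{decay}
|\omega(z+it)|\le\omega(z)\,(1+t^2/z^2)^{-1/4}.
\end{equation}
\end{lemma}
\textit{Proof.} The first assertions follow from (\ref{rk1}), Stirling's formula and the simple pole of $\zeta_F$. Each local factor of (\ref{rk1}) is at most as large at $z+it$ as at $z$, so it suffices to prove (\ref{decay}) for the factor at one infinite place. At a complex place this factor is $2\pi/z$, and the claim is clear. At a real place it is $\sqrt\pi\,\Gamma(\frac z2)/\Gamma(\frac{z+1}2)$. Put $\psi(x)=\log(1+t^2/x^2)$, a convex decreasing function of $x>0$. By the product formula for $\Gamma$, the squared modulus of the ratio of the values at $z+it$ and at $z$ is
\[
\exp\Big(-\sum_{j\ge0}\big(\psi(z+2j)-\psi(z+2j+1)\big)\Big).
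\]
By convexity the $j$-th term is at least $\frac12(\psi(z+2j)-\psi(z+2j+2))$, so the sum is at least $\frac12\psi(z)$. \hfill$\Box$

\medskip

We call $\lambda$ \emph{admissible for $w$} if $-\operatorname{Re}\la w\lambda,\gamma^\vee\ra>1$ for all $\gamma\in\Phi(w)$. For such $\lambda$ the Gindikin-Karpelevich formula states that
\begin{equation}\label{GK}
\int_{U^w(\A)}\phi_\lambda(puw)\,du=c_w(\lambda)\,\phi_{w\lambda}(p),\qquad c_w(\lambda)=\prod_{\gamma\in\Phi(w)}\omega(-\la w\lambda,\gamma^\vee\ra),
\end{equation}
for all $p$, and that the integral converges absolutely. For a simple reflection this is (\ref{rk1}), and the general case follows by induction on the length, see \cite{Lan}, \cite{Gar2} and \cite[Section 4.2]{Liu}. If $w=w'w''$ with $l(w)=l(w')+l(w'')$, then
\[
\Phi(w)=\Phi(w')\sqcup w'\Phi(w''),\qquad c_w(\lambda)=c_{w'}(w''\lambda)\,c_{w''}(\lambda).
\]

By Lemma \ref{cells}, the weight $\e L-\rho$ is admissible for every $w\in\cW$ as soon as $\operatorname{Re}\e>0$, and
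\begin{equation}\label{cw}
c_w(\e L-\rho)=\prod_{\alpha\in\Phi_+}\ \prod_{j=1}^{(\alpha,\nu)-\chi(y\alpha)}\omega(\rho_\alpha+k_\alpha j\e).
\end{equation}
The factors with $\alpha$ simple have a pole at $\e=0$, and their number is unbounded as $w$ varies. This is the source of the singularity in Theorem \ref{eis}.

\subsection{Averages over congruence subgroups}

For $m\ge1$ let $U_m$ be the normal subgroup of $\wh U$ corresponding to the roots of height at least $m$. Thus $U_1=\wh U$, and $U_m/U_{m+1}$ is a vector group which is central in $\wh U/U_{m+1}$. For a fixed $w$, the subgroup $U_M$ acts trivially on all vectors that we consider once $M$ is large. All integrals below may therefore be taken in the finite dimensional group $\wh U/U_M$. We define
\[
E_w^m(\lambda,b)=\int_{U_m(\A)/U_m(F)}E_w(\lambda,bu)\,du .
\]

\begin{prop}\label{partial}
Let $w=w'w''$ with $l(w)=l(w')+l(w'')$, and suppose that all roots in $\Phi(w)\setminus\Phi(w')$ have height at least $m$. If $\lambda$ is real and admissible for $w$, then
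\begin{equation}\label{stab}
E_w^m(\lambda,b)=c_{w''}(\lambda)\,E^m_{w'}(w''\lambda,b).
\end{equation}
If this quantity is finite, the identity also holds for complex weights with real part $\lambda$. In particular
\begin{equation}\label{ct}
E^1_w(\lambda,b)=c_w(\lambda)\,(a\sigma(\q))^{w\lambda+\wt\rho}.
\end{equation}
\end{prop}
\textit{Proof.} Let $\Xi$ be the product, in a fixed order, of the groups of $F$-points of the root subgroups for the roots of $\Phi(w)$ of height less than $m$. Since $U_m$ is normal, $\Xi$ is a set of representatives for the orbits of $U_m(F)$ on $\wh U(F)/S_w(F)$. Conjugation by $\xi\in\Xi$ preserves $U_m(F)$ and the measure on $U_m(\A)$. Unfolding each orbit gives
\[
E^m_w(\lambda,b)=\sum_{\xi\in\Xi}\int_{U_m(\A)/(U_m\cap S_w)(F)}\phi_\lambda(b\xi uw)\,du
=\sum_{\xi\in\Xi}\int_{(U_m\cap U^w)(\A)}\phi_\lambda(b\xi uw)\,du .
\]
In the last step we used $U_m=(U_m\cap U^w)(U_m\cap S_w)$ and the right $\wh U(\A)$-invariance of $\phi_\lambda$.

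By hypothesis the set $\Xi$ is the same for $w$ and for $w'$, and
\[
U_m\cap U^w=(U_m\cap U^{w'})\cdot w'U^{w''}w'^{-1},
\]
the Haar measure being the product measure. Integrating over the second factor by (\ref{GK}) gives (\ref{stab}). All terms are positive for real $\lambda$, and the complex case follows by Fubini's theorem. Taking $m=1$ and $w'=1$ gives (\ref{ct}). \hfill$\Box$

\section{Comparison of a Cell with Its Averages}

We now compare $E_w$ with $E_w^m$. Lemma \ref{norm} is a form of the estimates on Demazure modules in \cite{Gar3} and \cite[Sections 5.1 and 5.2]{Liu}. We include a proof because we need a bound that tends to $1$ with the size of the group element.

\subsection{Norms on truncated modules}

Let $\mathcal{I}$ be the set of positive roots, where $j\delta$ is counted $n$ times, once for each $\alpha\in\Delta$. For a real root $\gamma$ let $x_\gamma(z)$ be the usual root element. For the copy of $j\delta$ labelled by $\alpha$ put
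\[
x_\gamma(z)=\alpha^\vee(1+zt^j)=\exp\big(\alpha^\vee\otimes\log(1+zt^j)\big).
\]
The $x_\gamma$ with $\hgt\gamma=m$ give coordinates on $U_m/U_{m+1}$. At a finite place $v$ the elements $x_\gamma(z)$, $z\in\mathcal{O}_v$, lie in $G(\mathcal{O}_v[[t]])$ and so preserve the norm.

By (\ref{transl}) there is a constant $C_1$ such that $w\Lambda_i$ has depth at most $C_1\ell^2$ for all $w\in\cW$ and all $i$. Let $V_i(\ell)$ be the sum of the weight spaces of $V_i$ of depth at most $C_1\ell^2$. It is finite dimensional and stable under $\wh U$ and the torus. Hence its adelic points include all the vectors $b\xi wv_i$.

\begin{lemma}\label{norm}
Let $v$ be an infinite place, $\gamma\in\mathcal{I}$, and $z\in F_v$ of ordinary absolute value $|z|\le\frac12$. Then $x_\gamma(z)$ and its inverse have operator norm at most $\exp(C(\ell+\hgt\gamma)|z|)$ on $V_i(\ell)$.
\end{lemma}
\textit{Proof.} Every weight $\mu$ of $V_i$ satisfies $(\mu,\mu)\le(\Lambda_i,\Lambda_i)$ by \cite[Proposition 11.4]{Kac}. So the finite part of a weight of $V_i(\ell)$ has length $O(\ell)$, and $\la\mu,\gamma^\vee\ra=O(\ell+\hgt\gamma)$ for real $\gamma$.

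Suppose that $\gamma$ is real, with root vector $X_\gamma$. Decompose $V_i$ into an orthogonal sum of irreducible modules, spanned by weight vectors, for the copy of $\mathfrak{sl}_2$ attached to $\gam{}ma$. Adding $\gamma$ to a weight does not increase its depth. So a summand which is not orthogonal to $V_i(\ell)$ has its highest weight vector in $V_i(\ell)$, and its highest weight is an integer $p=O(\ell+\hgt\gamma)$. On such a summand $X_\gamma$ has norm at most $p$. Since $X_\gamma$ preserves $V_i(\ell)$, the bound for $\exp(\pm zX_\gamma)$ follows.

For imaginary roots let $P=\alpha^\vee\otimes t^j$. Then $[P,P^*]=j\kappa$ on $V_i$, with $\kappa>0$ depending only on $\alpha$ and $i$. The operator $P^*P$ preserves each weight space, and its eigenvalues are of the form $pj\kappa$ with $p\in\mathbb{Z}_{\ge0}$. An eigenvector for $pj\kappa$ is not killed by $P^p$, so it has depth at least $pj$. Hence $\|P\|\le C\ell$ on $V_i(\ell)$, uniformly in $j$. It follows that $\alpha^\vee\otimes\log(1+zt^j)$ has norm at most $2C\ell|z|$. \hfill$\Box$

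\subsection{Fundamental domains}

Let $B(R)\subset\A$ be the set of adeles which are integral at the finite places and have ordinary absolute value at most $R$ at the infinite places. Its volume is a constant times $R^r$.

\begin{lemma}\label{adele}
There is a constant $C_F$ such that, for every idele $\eta$, the lattice $\eta F\subset\A$ has a Borel fundamental domain contained in $B(C_F|\eta|^{1/r})$. If $2R<|\eta|^{1/r}$, then $B(R)$ is contained in some fundamental domain for $\eta F$.
\end{lemma}
\textit{Proof.} The first assertion is unaffected if we multiply $\eta$ by an element of $F^\times$, or by the same positive real number at all infinite places. So we may assume that $\eta$ lies in a fixed compact set of ideles. By strong approximation every class modulo $\eta F$ has a representative integral at all finite places. This representative may still be changed by the lattice $\eta_\infty\mathfrak{a}\subset F\otimes\R$, where the fractional ideal $\mathfrak{a}$ takes finitely many values. These lattices have bounded covering radius. For the second assertion, a nonzero element of $\eta F$ has norm $|\eta|$, so it is not a difference of two points of $B(R)$. \hfill$\Box$

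\medskip

Consider the lattice $\Gamma_m=bU_m(F)b^{-1}$ in $U_m(\A)$. The element $u_0$ acts trivially on each $U_j/U_{j+1}$. So the image of $\Gamma_j$ in this vector group is $\bigoplus_{\hgt\gamma=j}\eta_\gamma F$, where $\eta_\gamma=\gamma(a\sigma(\q))^{-1}$. The coefficient of $\delta$ in $\gamma$ is at least $h^{-1}\hgt\gamma-1$, and therefore
\begin{equation}\label{eta}
|\eta_\gamma|^{1/r}\le C\theta_0^{\hgt\gamma},\qquad\theta_0=|\q|^{-1/(rh)}<1 .
\end{equation}
Choose a fundamental domain $D_\gamma$ for $\eta_\gamma F$ for each $\gamma$, and form the product in order of increasing height
\begin{equation}\label{box}
\Pi=\prod_{\hgt\gamma\ge m}x_\gamma(D_\gamma).
\end{equation}
Reducing successively modulo $U_{m+1},U_{m+2},\ldots$ shows that $\Pi$ is a fundamental domain for $U_m(\A)/\Gamma_m$. The invariant probability measure is the product of the normalized measures on the $D_\gamma$. Thus $\Omega=b^{-1}\Pi b$ is a fundamental domain for $U_m(\A)/U_m(F)$, and $b\Omega=\Pi b$.

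\subsection{The comparison}

Fix $\theta$ with $\theta_0<\theta<1$.

\begin{prop}\label{compare}
There is an integer $m_0$, depending only on $F,G,a,\q$, such that the following holds for all $w\in\cW$ and all real $\lambda$ admissible for $w$.
\\
$(i)$ For $m\ge m_0$ there is a fundamental domain $\Omega_m$ for $U_m(\A)/U_m(F)$ such that
\begin{equation}\label{pointwise}
\big|\log|bu\xi wv_i|-\log|b\xi wv_i|\big|\le C\ell\theta^m
\end{equation}
for all $u\in\Omega_m$, $\xi\in U^w(F)$ and $0\le i\le n$. Consequently
\begin{equation}\label{harnack}
E_w(\lambda,b)=E_w^m(\lambda,b)\exp\big(O(\|\lambda\|\ell\theta^m)\big).
\end{equation}
$(ii)$ We have $E_w(\lambda,b)\le\exp(C\|\lambda\|\log^2\ell)\,E^1_w(\lambda,b)<\infty$.
\end{prop}
\textit{Proof.} $(i)$ Take $D_\gamma\subset B(C_F|\eta_\gamma|^{1/r})$ in (\ref{box}). By (\ref{eta}) these radii are at most $\frac12$ if $m_0$ is large. An element of $\Pi$ preserves the norm at every finite place. The number of roots of a given height is bounded. So by Lemma \ref{norm}, at an infinite place this element and its inverse have norm on $V_i(\ell)$ at most
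\[
\exp\Big(C\sum_{j\ge m}(\ell+j)\theta_0^j\Big)\le\exp(C\ell\theta^m).
\]
Since $b\Omega=\Pi b$, this proves (\ref{pointwise}). Now use (\ref{phi}), sum over $\xi$ and integrate over $u$ to get (\ref{harnack}).

$(ii)$ Let $m_1\ge m_0$ be the least integer with $\ell\theta^{m_1}\le1$, so that $m_1=O(\log\ell)$. Apply (\ref{box}) with $m=1$. For $\hgt\gamma\ge m_1$ choose $D_\gamma$ as in $(i)$. For each of the $O(\log\ell)$ remaining roots choose $D_\gamma\supset B(R_\gamma)$, where $R_\gamma=\min(\ell^{-1},\frac13|\eta_\gamma|^{1/r})$. Since $D_\gamma$ has volume $|\eta_\gamma|\le C$, the set $B(R_\gamma)$ occupies a proportion $\gg\ell^{-r}$ of it.

Let $\Pi'\subset\Pi$ be obtained by replacing these $D_\gamma$ by $B(R_\gamma)$. Then $\Pi'$ has normalized measure at least $\exp(-C\log^2\ell)$. By Lemma \ref{norm}, the elements of $\Pi'$ and their inverses have norm at most $\exp(C\log^2\ell)$ on $V_i(\ell)$ at each infinite place. Restricting the integral $E^1_w$ to $b^{-1}\Pi'b$ gives the first inequality. Finiteness follows from (\ref{ct}). \hfill$\Box$

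\subsection{The limit along a ray}

Let $w\in\cW$, and let $\mu$ be a real weight such that $w^{-1}\mu$ is admissible for $w$. Define
\[
R_w(\mu)=\frac{E_w(w^{-1}\mu,b)}{E^1_w(w^{-1}\mu,b)},\qquad R^m_w(\mu)=\frac{E^m_w(w^{-1}\mu,b)}{E^1_w(w^{-1}\mu,b)} .
\]
These positive numbers depend only on $\mu$ modulo $\delta$. The mean of $R_w(\mu)$ over $u_0\in\wh U(F)\backslash\wh U(\A)$ is $1$.

Fix $y\in W$, and put $\nu_j=2j\rho^\vee$ and $w_j=yT_{-\nu_j}\in\cW$ for $j\ge1$. Suppose that $w=yT_{-\nu}$ with $\nu-\nu_j$ dominant. By (\ref{inv}) we have $\Phi(w_j)\subset\Phi(w)$, so the lengths add in the factorization
\begin{equation}\label{fact}
w=w_j\,T_{-(\nu-\nu_j)}.
\end{equation}
The roots in $\Phi(w)\setminus\Phi(w_j)$ have $\delta$-coefficient at least $2j$, hence height at least $j$. Dividing (\ref{stab}) for $m=j$ by the corresponding identity for $E^1_w$, which follows from (\ref{ct}), we obtain
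\begin{equation}\label{Rstab}
R^j_w(\mu)=R^j_{w_j}(\mu).
\end{equation}

\begin{prop}\label{limit}
Let $x$ be a point of the open dominant chamber and put $\mu_0=-y(\rho+x)$.
\\
$(i)$ The limit $R_y(x,g)=\lim_{j\to\infty}R_{w_j}(\mu_0)$ exists and is positive. Its mean over $u_0$ is $1$.
\\
$(ii)$ Let $\e\to0^+$, and let $\nu\in Q^\vee$ vary so that $\e\nu\to x$. Then, with $w=yT_{-\nu}$,
\[
E_w(\e L-\rho,b)\sim R_y(x,g)\,E^1_w(\e L-\rho,b).
\]
\end{prop}
\textit{Proof.} Let $\mu=\kappa L-y\zeta'$ be a weight such that $w_{j+1}^{-1}\mu$ is admissible for $w_{j+1}$, where $j\ge m_0$. Assume that $\zeta'$ and $j\kappa$ stay in fixed bounded sets. Modulo $\delta$ we have $w_j^{-1}\mu=\kappa L-\zeta'+\kappa\nu_j$. So $\|w_j^{-1}\mu\|$ and $\|w_{j+1}^{-1}\mu\|$ are bounded. Apply (\ref{harnack}) with $m=j$ to $w_j$ and to $w_{j+1}$, and use (\ref{Rstab}) with $w=w_{j+1}$. This gives
\begin{equation}\label{step}
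R_{w_{j+1}}(\mu)=R_{w_j}(\mu)\exp(O(j\theta^j)).
\end{equation}

$(i)$ For $\gamma=y\alpha+j'\delta$ with $\alpha\in\Phi_+$ we have $-\la\mu_0,\gamma^\vee\ra=\la\rho+x,\alpha^\vee\ra>1$. So (\ref{step}) applies to $\mu_0$ for all $j\ge m_0$, and $\log R_{w_j}(\mu_0)$ converges. By (\ref{step}) and Proposition \ref{compare}$(ii)$ the numbers $R_{w_j}(\mu_0)$ are bounded uniformly in $j$ and $u_0$. The assertion on the mean follows by dominated convergence.

$(ii)$ Put $\mu=w(\e L-\rho)$. By (\ref{wl}), $\mu\equiv\e L-y(\rho+\e\nu)$ modulo $\delta$, and this tends to $\mu_0$. Let $m$ be the least integer with $\theta^m\le\e^2$. Then $m=O(\log(1/\e))$ and $\ell=O(1/\e)$, and $\nu-\nu_m$ is dominant for small $\e$. By (\ref{harnack}), (\ref{Rstab}) and (\ref{harnack}) again,
\[
R_w(\mu)=R^m_w(\mu)e^{O(\e)}=R^m_{w_m}(\mu)e^{O(\e)}=R_{w_m}(\mu)e^{O(\e)}.
\]
Fix $J\ge m_0$. For $j\le m$ the weight $w_j^{-1}\mu$ is admissible for $w_j$, because $\Phi(w_j)\subset\Phi(w)$. So (\ref{step}) gives
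\[
R_w(\mu)=R_{w_J}(\mu)\exp\big(O(\e+J\theta^J)\big).
\]
The series $E_{w_J}(\lambda,b)$ is a sum of exponentials of affine functions of $\lambda$. It is therefore convex, hence continuous, on the open set of real admissible weights, where it is finite. Thus $R_{w_J}(\mu)\to R_{w_J}(\mu_0)$. Now let $\e\to0$ and then $J\to\infty$. \hfill$\Box$

\section{The Eisenstein Series near the Critical Level}

In this section we prove Theorem \ref{eis} by Laplace's method. We abbreviate $E_w(\e L-\rho,b)$ to $E_w[\e]$, and similarly for $E^m_w$. By (\ref{wl}), (\ref{cw}) and (\ref{ct}),
\begin{equation}\label{explicit}
E^1_w[\e]=a^{\wt\rho+\e L-y(\rho+\e\nu)}\,e^{-Q((\rho,\nu)+\e(\nu,\nu)/2)}\prod_{\alpha\in\Phi_+}\ \prod_{j=1}^{(\alpha,\nu)-\chi(y\alpha)}\omega(\rho_\alpha+k_\alpha j\e).
\end{equation}

\subsection{The variational problem}

\begin{lemma}\label{var}
The function $f$ in $(\ref{f})$ has a unique maximum point $x_0$. It lies in the open chamber, $A=f(x_0)$ is positive, the Hessian of $f$ at $x_0$ is negative definite, and
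\begin{equation}\label{concave}
f(x)\le A-\frac Q2|x-x_0|^2
\end{equation}
on the closed chamber. Moreover $\rho+x_0$ is the unique solution of $(\ref{bethe})$.
\end{lemma}
\textit{Proof.} By Lemma \ref{omega} the integrands in (\ref{f}) are decreasing, with at worst a logarithmic singularity at $0$. So $f+\frac Q2|x|^2$ is continuous and concave on the closed chamber and smooth in its interior. Hence $f$ is strictly concave and tends to $-\infty$, and it has a unique maximum point.

At a boundary point some simple root $\alpha$ vanishes. The derivative of $f$ in the direction $\rho^\vee$ is then $+\infty$, because $\omega$ has a pole at $\rho_\alpha=1$. So $x_0$ is interior and $A>f(0)=0$. The assertion on the Hessian and (\ref{concave}) follow from the concavity of $f+\frac Q2|x|^2$. Finally $\rho_\alpha+k_\alpha(\alpha,x)=\la\rho+x,\alpha^\vee\ra$, so (\ref{bethe}) is the equation for a critical point in the open chamber. \hfill$\Box$

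\subsection{Cells far from the maximum}

\begin{lemma}\label{tail}
There is $\kappa>0$ such that for all sufficiently small $\e>0$,
\[
\sum_{w\in\cW,\ |\e\nu-x_0|\ge\frac12\e^{2/5}}E_w[\e]\le e^{A/\e}\exp(-\kappa\e^{-1/5}).
\]
\end{lemma}
\textit{Proof.} As $\log\omega$ is decreasing, we have for every integer $p\ge0$
\[
\sum_{j=1}^p\log\omega(\rho_\alpha+k_\alpha j\e)\le\frac1\e\int_0^{p\e}\log\omega(\rho_\alpha+k_\alpha z)\,dz .
\]
When $\chi(y\alpha)=1$ the last term $j=(\alpha,\nu)$ is missing from (\ref{explicit}). By the lower bound in Lemma \ref{omega}, this increases the logarithm by at most $C\log\ell$. Put $\varrho=|\e\nu-x_0|$. From (\ref{explicit}), (\ref{concave}) and Proposition \ref{compare}$(ii)$ we get
\[
\log E_w[\e]\le\frac A\e-\frac{Q\varrho^2}{2\e}+C\e|\nu|+C\log^2\ell .
\]
Here $\e|\nu|\le C+\varrho$ and $\ell\le C(1+\varrho)/\e$. So for small $\e$ the right side is at most
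\[
\frac A\e-\frac{Q\varrho^2}{4\e}+C\log^2\frac1\e .
\]
If $\varrho\ge\frac12\e^{2/5}$ then $Q\varrho^2/(8\e)\ge Q\e^{-1/5}/32$. Also $\sum_{\nu\in Q^\vee}\exp(-Q\varrho^2/(8\e))=O(\e^{-n/2})$, and at most $|W|$ elements $w$ have the same $\nu$. The lemma follows. \hfill$\Box$

\subsection{Cells near the maximum}

Let
\[
\cW_\e=\{w\in\cW\mid|\e\nu-x_0|\le\e^{2/5}\}.
\]
For small $\e$, every $\nu\in Q^\vee$ satisfying this inequality is regular dominant, and it occurs with every $y\in W$.

\begin{lemma}\label{EM}
Uniformly for $w\in\cW_\e$, as $\e\to0^+$,
\[
E^1_w[\e]\sim\Big(\frac\e{2\pi}\Big)^{n/2}D^{1/2}C_0\;e^{f(\e\nu)/\e}\;a^{\wt\rho-y\zeta}\prod_{\alpha\in\Phi_+}\omega(\la\zeta,\alpha^\vee\ra)^{\frac12\operatorname{sgn}(y\alpha)}.
\]
\end{lemma}
\textit{Proof.} Fix $\alpha\in\Phi_+$. Put $p=(\alpha,\nu)$, $z_1=p\e$ and $\varphi(z)=\omega(\rho_\alpha+k_\alpha z)$. Then $z_1\to(\alpha,x_0)>0$ and $\varphi(z_1)\to\omega(\la\zeta,\alpha^\vee\ra)$. If $\alpha$ is not simple, $\log\varphi$ is smooth on $[0,\infty)$, and the trapezoidal rule gives
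\[
\prod_{j=1}^p\varphi(j\e)\sim\Big(\frac{\varphi(z_1)}{\omega(\rho_\alpha)}\Big)^{1/2}\exp\Big(\frac1\e\int_0^{z_1}\log\varphi\Big).
\]
If $\alpha$ is simple, apply the same rule to $z\varphi(z)$, which is smooth and positive on $[0,\infty)$ with value $\omega^*/k_\alpha$ at $0$. By Stirling's formula,
\[
\prod_{j=1}^p(j\e)^{-1}\sim\Big(\frac{\e}{2\pi z_1}\Big)^{1/2}\exp\Big(-\frac1\e\int_0^{z_1}\log z\,dz\Big).
\]
Multiplying the two formulas, we find
\[
\prod_{j=1}^p\varphi(j\e)\sim\Big(\frac{\e k_\alpha\varphi(z_1)}{2\pi\omega^*}\Big)^{1/2}\exp\Big(\frac1\e\int_0^{z_1}\log\varphi\Big).
\]
If $y\alpha<0$ we must omit the factor $\varphi(z_1)$ belonging to $j=p$. Substituting in (\ref{explicit}) proves the lemma. \hfill$\Box$

\medskip

\textit{Proof} of Theorem \ref{eis}. Define
\begin{equation}\label{Cg}
\cC(g)=C_0\sum_{y\in W}R_y(x_0,g)\,a^{\wt\rho-y\zeta}\prod_{\alpha\in\Phi_+}\omega(\la\zeta,\alpha^\vee\ra)^{\frac12\operatorname{sgn}(y\alpha)}>0 .
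\end{equation}
Let $\mathcal{H}$ be the Hessian of $-f$ at $x_0$, viewed as a quadratic form. For $|\e\nu-x_0|\le\e^{2/5}$, Taylor's formula gives
\[
\frac{f(\e\nu)}\e=\frac A\e-\frac12\,\mathcal{H}\big(\e^{1/2}(\nu-x_0/\e)\big)+O(\e^{1/5}).
\]
So the sum of $e^{f(\e\nu)/\e}$ over these $\nu$ is a Riemann sum for a Gaussian integral, and it is asymptotic to $e^{A/\e}(2\pi/\e)^{n/2}D^{-1/2}$. Proposition \ref{limit}$(ii)$ applies to every sequence of elements $w\in\cW_\e$ with $\e\to0$ and $y$ fixed, so it holds uniformly on $\cW_\e$. Together with Lemma \ref{EM} this gives
\[
\sum_{w\in\cW_\e}E_w[\e]\sim\cC(g)e^{A/\e}.
\]
By Lemma \ref{tail} the remaining cells contribute $o(e^{A/\e})$. This proves the asymptotic formula in $(i)$.

In particular the series converges for all small $\e>0$. So only finitely many points have height below any given bound, and the series converges absolutely for $\operatorname{Re}s>h^\vee$. If it converged at some real $s\le h^\vee$, then $E(h^\vee+\e,g)$ would stay bounded as $\e\to0$, which is not the case. This completes $(i)$.

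Now $\cC(g)=\lim e^{-A/\e}E(h^\vee+\e,g)$. The series $E(s,g)$ has the invariance properties listed in $(ii)$, and $E(s,zg)=|z|^sE(s,g)$. This gives $(ii)$. Finally $(iii)$ follows from (\ref{Cg}) and Proposition \ref{limit}$(i)$. \hfill$\Box$

\section{Counting Points}

The asymptotic formula for $E(s,g)$ on the real axis does not determine $N(X,g)$ up to a factor $1+o(1)$. We also need to know that the logarithms of the heights are smoothly distributed. This will come from the factorization (\ref{stab}) for complex weights.

Throughout this section $X\to\infty$, and we put
\[
Y=\log X,\qquad\e=(A/Y)^{1/2},\qquad s=h^\vee+\e,\qquad\tau=(2A)^{1/2}\e^{-3/2}.
\]
Let $m$ be the least integer with $\theta^m\le\e^2$. Define a positive measure $\mathfrak{m}$ on $\R$ by
\[
\int\varphi\,d\mathfrak{m}=\sum_{w\in\cW_\e}\int_{U_m(\A)/U_m(F)}\ \sum_{\xi\in U^w(F)}\varphi\big(\log|bu\xi wv_0|\big)\,du .
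\]
Its Laplace transform is
\[
M(z)=\int e^{-(h^\vee+z)x}\,d\mathfrak{m}(x)=\sum_{w\in\cW_\e}E^m_w[z],\qquad\operatorname{Re}z>0 .
\]
Let $Z$ be a real random variable with law $M(\e)^{-1}e^{-sx}\,d\mathfrak{m}(x)$.

\subsection{A local limit theorem}

\begin{lemma}\label{clt}
We have $M(\e)\sim\cC(g)e^{A/\e}$, and $(Z-Y)/\tau$ converges in law to a standard normal variable.
\end{lemma}
\textit{Proof.} Fix a real number $t$ and put $\e'=\e+t/\tau=\e(1+O(\e^{1/2}))$. For $w\in\cW_\e$ we have $\ell\theta^m=O(\e)$, so $E^m_w[\e']=E_w[\e']e^{O(\e)}$ by (\ref{harnack}). For $w\notin\cW_\e$ and small $\e$,
\[
|\e'\nu-x_0|\ge(1-o(1))\e^{2/5}-O(\e^{1/2})\ge\tfrac12\e'^{2/5}.
\]
So Lemma \ref{tail} and Theorem \ref{eis}$(i)$, applied with $\e'$, give $M(\e')\sim\cC(g)e^{A/\e'}$. The case $t=0$ is the first assertion. Since $Y=A/\e^2$ and $\tau^2=2A/\e^3$,
\[
\mathbb{E}\,e^{-t(Z-Y)/\tau}=e^{tY/\tau}\,\frac{M(\e')}{M(\e)}\sim\exp\Big(\frac{tY}\tau+\frac A{\e'}-\frac A\e\Big)=\exp\Big(\frac{t^2}2+O(\e^{1/2})\Big).
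\]
Convergence of the moment generating functions for all real $t$ implies convergence in law \cite{Cur}. \hfill$\Box$

\begin{lemma}\label{fourier}
There is $\kappa>0$ such that for small $\e$ and all real $t$,
\[
|M(\e+it)|\le\frac{M(\e)}{1+\kappa\tau^2t^2}.
\]
\end{lemma}
\textit{Proof.} Let $w\in\cW_\e$. For small $\e$ the element $\nu-\nu_m$ is dominant. So Proposition \ref{partial} applies to the factorization (\ref{fact}) with $j=m$, and gives
\[
E^m_w[z]=E^m_{w_m}\big(T_{-(\nu-\nu_m)}(zL-\rho),b\big)\prod_{\alpha\in\Phi_+}\ \prod_{j=1}^{(\alpha,\nu-\nu_m)}\omega(\rho_\alpha+k_\alpha jz).
\]
Since $|\phi_\lambda|=\phi_{\operatorname{Re}\lambda}$, the modulus of the first factor at $z=\e+it$ is at most its value at $z=\e$. The same is true of each factor $\omega$, and for some of them we use the stronger bound (\ref{decay}).

Fix a simple root $\alpha$ and put $p=(\alpha,x_0)/3$. For small $\e$ the product contains the factors with $p/\e\le j\le2p/\e$, and there are at least $p/(2\e)$ of them. In these factors the real part of the argument is bounded, and its imaginary part is at least $p|t|/\e$ in absolute value. Hence, for some $\kappa_1>0$,
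\[
|E^m_w[\e+it]|\le E^m_w[\e]\,\Big(1+\frac{\kappa_1t^2}{\e^2}\Big)^{-p/(8\e)}\le E^m_w[\e]\,\Big(1+\frac{p\kappa_1t^2}{8\e^3}\Big)^{-1},
\]
the last step by Bernoulli's inequality. Summing over $w$ proves the lemma. \hfill$\Box$

\begin{prop}\label{llt}
For small $\e$ the variable $Z$ has a continuous density $P$, and
\[
\sup_{x\in\R}\Big|\tau P(Y+\tau x)-\frac{e^{-x^2/2}}{\sqrt{2\pi}}\Big|\longrightarrow0 .
\]
\end{prop}
\textit{Proof.} By Lemma \ref{clt} the characteristic function of $(Z-Y)/\tau$ tends to $e^{-t^2/2}$ pointwise. By Lemma \ref{fourier} it is bounded by the integrable function $(1+\kappa t^2)^{-1}$. So it converges in $L^1(\R)$, and the claim follows by Fourier inversion. \hfill$\Box$

\subsection{The asymptotic formula}

We can now complete the argument.

\medskip

\textit{Proof} of Theorem \ref{main} and Corollary \ref{typical}. Write $N(X,g)=N_1+N_2$, where $N_1$ counts the points in the cells of $\cW_\e$. Lemma \ref{tail} gives
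\begin{equation}\label{N2}
N_2\le X^s\sum_{w\notin\cW_\e}E_w[\e]\le X^se^{A/\e}\exp(-\kappa\e^{-1/5})=o\big(X^se^{A/\e}\tau^{-1}\big).
\end{equation}
By (\ref{pointwise}), for $w\in\cW_\e$ an element $u\in\Omega_m$ changes the logarithm of the height by at most $C\e$. Therefore
\[
\mathfrak{m}\big((-\infty,Y-C\e]\big)\le N_1\le\mathfrak{m}\big((-\infty,Y+C\e]\big).
\]
On the other hand
\[
\mathfrak{m}\big((-\infty,Y\pm C\e]\big)=\frac{M(\e)X^s}\tau\int_{-\infty}^{\pm C\e}e^{sx}\,\tau P(Y+x)\,dx .
\]
By Proposition \ref{llt} the function $\tau P(Y+x)$ is uniformly bounded, and it tends to $(2\pi)^{-1/2}$ for each fixed $x$. Since $s$ decreases to $h^\vee>0$, the integral tends to $(h^\vee\sqrt{2\pi})^{-1}$. With Lemma \ref{clt} and (\ref{N2}) we obtain
\[
N(X,g)\sim N_1\sim\frac{\cC(g)\,X^{h^\vee}e^{\e Y+A/\e}}{h^\vee\sqrt{2\pi}\,\tau}.
\]
Finally $\e Y+A/\e=2\sqrt{AY}$ and $\sqrt{2\pi}\,\tau=2\sqrt\pi\,A^{-1/4}Y^{3/4}$. This proves Theorem \ref{main}.

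The relation $N(X,g)\sim N_1$ is the first assertion of Corollary \ref{typical}, the cell of $yT_{-\nu}$ being indexed so that its dominant conjugate is $\nu$. A Schubert variety is a finite union of cells, and none of these belongs to $\cW_\e$ when $\e$ is small. This gives the second assertion. \hfill$\Box$

\end{document}
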